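\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\rot}{\operatorname{rot}}

\title[Euler class one and tight contact structures]
{On the Euler class one conjecture\\ for tight contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of Yi Liu provides, on some finite cover of any oriented closed
hyperbolic $3$--manifold, an even class of dual Thurston norm one which no
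weakly symplectically fillable contact structure has as its real Euler class.
This paper gives a short proof, without Floer homology or pseudo-Anosov
dynamics. The proof rules out all tight contact structures.
\end{abstract}

\maketitle

\section{Introduction}

The Euler class of a transversely oriented plane field on an oriented closed
$3$--manifold $M$ is an even lattice point of $H^2(M;\R)$. Its dual Thurston
norm is at most $1$ if the plane field is tangent to a taut foliation
\cite{Thu}, or is a tight contact structure \cite{Eli}. Thurston proposed that
foliations account for all the even lattice points on the unit sphere.

\begin{conjecture}[Euler Class One]\label{ecoc}
On an oriented closed hyperbolic $3$--manifold, transversely oriented taut
foliations realize all the even lattice points of dual Thurston norm $1$ as
real Euler classes.
\end{conjecture}

Gabai realized the vertices of the dual unit ball; see \cite{GY}. The first
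counter-examples are due to Yazdi \cite{Yaz20}, and rely on his joint work with
Gabai \cite{GY}. Yazdi asked whether the conjecture holds for tight contact
structures. Sivek and Yazdi \cite{SY} then realized the classes in those
counter-examples by (possibly negative) weakly symplectically fillable contact
structures. However, Liu \cite[Theorem 1.2]{Liu} showed that the fillable
version of the conjecture fails on some finite cover of every oriented closed
hyperbolic $3$--manifold. A recent survey is \cite{Yaz26}.

We give a simpler proof of Liu's theorem, in the following stronger form.

\begin{theorem}\label{main}
Let $M$ be an oriented closed hyperbolic $3$--manifold. Then $M$ has a
connected finite cover $\tilde M$ carrying an even lattice point
$\tilde w\in H^2(\tilde M;\R)$ of dual Thurston norm $1$, such that no tight
contact structure on $\tilde M$ has real Euler class $\tilde w$.
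\end{theorem}

\begin{corollary}[Liu]\label{fillable}
Theorem \ref{main} holds with ``weakly symplectically fillable'' in place of
``tight''. Moreover, Conjecture \ref{ecoc} fails for $\tilde M$.
\end{corollary}

Indeed, weakly symplectically fillable contact structures are tight, by
Eliashberg and Gromov (see \cite[Theorem 12.1.10]{OS}), and any transversely
oriented taut foliation on $\tilde M$ can be approximated by such structures
\cite{ET,Bow,KR}. Theorem \ref{main} also answers Yazdi's question in the
negative. We are not aware of an earlier answer.

\subsection*{Ingredients}
The obstruction comes down to the fact that
\[ 4x+3y=2 \]
has no solution in nonnegative integers.

Consider a $2$--complex $K$ in a tight contact $3$--manifold, made of compact
surfaces, called pages, which meet along a link. Put the link in a Legendrian
position of maximal nonpositive twisting. Then the relative Euler number of each
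page exceeds its Euler characteristic by a nonnegative \emph{integer}. We design
$K$ so that an excess of $1/2$ on one page, and of $0$ on the others, still
defines an even cohomology class $w_K$. A tight contact structure with this
Euler class would solve the above equation. Next, starting from two crossing
surface subgroups, we embed such a complex $K$ in a finite cover $\tilde M$ as a
retract. The pullback of $w_K$ under the retraction is the class $\tilde w$.

Two features are shared with Liu's proof: the class misses an extremal value by
$2$, and the cover comes from the virtual retraction theorem of Agol and
Haglund--Wise. Liu's obstruction combines the Ozsv\'ath--Szab\'o nonvanishing
theorem, the isomorphisms among Heegaard, monopole and periodic Floer homology,
and Cotton-Clay's computation for pseudo-Anosov maps. His covers are built using
virtual fibering, Fried cones, Markov partitions, and Gabai's theorems on the
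Thurston norm in covers. None of these is needed here. We use instead the basic
theory of convex surfaces and classical theorems of Kneser, Scott, Johannson,
Susskind--Swarup and Gitik. We also use the Kahn--Markovic surfaces, on which
Agol's theorem already depends.

Several of the ideas have precedents. Maximizing the twisting to exclude
boundary-parallel dividing arcs is a standard device; see \cite{Kan,Hon,CGH}.
The strategy of retracting a finite cover onto a specially designed
$2$--complex is due to Sun \cite{Sun}, who used it to prescribe homological
torsion; see also \cite{CG}. For the same purpose, Ascari and Fruchter \cite{AF}
encode linear equations by gluing together covers of surfaces, much as we do.
Our use of Johannson's theorem follows the study of books of $I$--bundles in
\cite{AC,CM}.

\subsection*{Organization}
Section \ref{Sec-prelim} states the results that we quote. Section
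\ref{Sec-obstruction} introduces the complex $K$ and proves the obstruction.
Section \ref{Sec-virtual} places $K$ in a finite cover. Section \ref{Sec-proof}
computes the dual norm and proves Theorem \ref{main}. Section
\ref{Sec-discussion} comments on the scope of the argument.

\section{Preliminary}\label{Sec-prelim}

This section fixes terminology and lists the known results to be used.

\subsection{The dual Thurston norm}
For an oriented closed surface $\Sigma$, let $\chi_-(\Sigma)$ be the sum of
$\max(0,-\chi)$ over its components. Let $M$ be an oriented closed hyperbolic
$3$--manifold. The Thurston norm on $H_2(M;\R)$ assigns to an integral class the
least value of $\chi_-$ among its embedded representatives \cite{Thu}. Hence
$w\in H^2(M;\R)$ has dual norm at most $1$ if and only if
$|\langle w,[\Sigma]\rangle|\le\chi_-(\Sigma)$ for all embedded $\Sigma$. The
dual norm equals $1$ if, in addition, equality holds for some $\Sigma$ with
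$\chi_-(\Sigma)>0$. The class $w$ is an \emph{even lattice point} if it is twice
the image of an integral class, or equivalently, if it takes even values on
$H_2(M;\Z)$.

Kneser's inequality \cite{Kne} says that a map $\Sigma\to\Sigma'$ of degree $n$
between oriented closed surfaces, with $\Sigma'$ connected, satisfies
\begin{equation}\label{kneser}
|n|\,\chi_-(\Sigma')\le\chi_-(\Sigma).
\end{equation}

\subsection{Convex surfaces}
Contact structures are positive and transversely oriented. For a framed
Legendrian knot $c$ in $(M,\xi)$, denote by $\tw(c)\in\Z$ the twisting of $\xi$
along $c$ relative to the framing. Every link is isotopic to a Legendrian link,
and stabilizing a component lowers its twisting by $1$.

Let $R\subset M$ be an oriented connected compact surface with nonempty
Legendrian boundary. Curves on $R$ are framed by $R$. Denote by $\rot(R)\in\Z$
the Euler number of $\xi|_R$ relative to a nowhere zero vector field tangent to
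$\partial R$. The direction of this field on each circle is immaterial, since
$v$ and $-v$ are homotopic as nowhere zero sections of $\xi$.

The following facts are due to Giroux \cite{Gir}, Kanda \cite{Kan} and Honda;
see \cite[Sections 3, 4.2 and 5.3]{Hon}, and also \cite{HKM} for (C4). All the
isotopies take place in an arbitrarily small neighborhood of $R$.

\begin{itemize}
\item[(C1)] If $\tw(c)\le0$ for every component $c$ of $\partial R$, then an
isotopy fixing $\partial R$ makes $R$ \emph{convex}. A convex surface has a
\emph{dividing set} $\Gamma$. This is a properly embedded $1$--manifold which
splits $R$ into compact subsurfaces $R_+$ and $R_-$ with $R_+\cap R_-=\Gamma$.
One has
\[ \rot(R)=\chi(R_+)-\chi(R_-),\qquad \tw(c)=-\tfrac12\,\#(c\cap\Gamma), \]
where $c$ is any Legendrian circle in $R$, possibly a boundary circle.
\item[(C2)] (Giroux's criterion.) If $\xi$ is tight, no closed component of
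$\Gamma$ bounds a disk in $R$.
\item[(C3)] (Legendrian realization.) A simple closed curve $c$ in the interior
of $R$, transverse to $\Gamma$, is \emph{nonisolating} if the closure of every
component of $R\setminus(\Gamma\cup c)$ meets $\Gamma$. Such a curve can be made
Legendrian by an isotopy of $R$ through convex surfaces with Legendrian
boundary, preserving the dividing set.
\item[(C4)] (Folding.) If $c$ is nonisolating and disjoint from $\Gamma$, then
$R$ is isotopic to a convex surface with Legendrian boundary whose dividing set
consists of $\Gamma$ and two parallel copies of $c$.
\end{itemize}

\subsection{Subgroups and homotopy equivalences}
Let $M=\HH^3/\Pi$ be an oriented closed hyperbolic $3$--manifold. A subgroup
$A\le\Pi$ is quasiconvex if and only if it is convex cocompact. Denote its limit
set by $\Lambda_A$. A subgroup of a group is \emph{separable} if it is an
intersection of finite-index subgroups.

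\begin{itemize}
\item[(G1)] Any two distinct points of $\partial\HH^3$ are separated by the
limit circle of a quasiconvex subgroup of $\Pi$ which is the fundamental group
of an orientable closed surface (\cite{KM}; see \cite[Corollary 5.2]{BW}).
\item[(G2)] If $A,B\le\Pi$ are quasiconvex, then $C=A\cap B$ is finitely
generated, and $\Lambda_C=\Lambda_A\cap\Lambda_B$ \cite{SS}. Moreover, there is
a finite set $\Omega\subset\Pi\setminus C$, such that $A'*_CB'\to\Pi$ is
injective for all subgroups $C\le A'\le A$ and $C\le B'\le B$ disjoint from
$\Omega$ \cite[Theorem 1]{Git}.
\item[(G3)] Every finitely generated subgroup of a closed surface group is
separable, and is the fundamental group of a $\pi_1$--injective compact
subsurface in some finite cover \cite{Sco}.
\item[(G4)] Let $H\le\Pi$ be finitely generated and not virtually a closed
surface group. Then $H$ is quasiconvex
\cite[Theorem 4.1.2 and Proposition 4.4.2]{AFW}. Hence $H$ is separable, and is
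a retract of a finite-index subgroup of $\Pi$
(\cite{Ago}, \cite[Theorem 7.3]{HW}). By separability, every compact subset of
$\HH^3/H$ embeds in $\HH^3/\Pi'$ for some finite-index subgroup $\Pi'\le\Pi$
containing $H$ \cite[Lemma 1.4]{Sco}.
\item[(G5)] Let $N_0$ and $N$ be orientable compact irreducible $3$--manifolds
with nonempty incompressible boundary, and with characteristic submanifolds
$V_0$ and $V$. Any homotopy equivalence $N_0\to N$ can be homotoped to restrict
to a homotopy equivalence $V_0\to V$ and to a homeomorphism
$\overline{N_0\setminus V_0}\to\overline{N\setminus V}$
(\cite[Theorem 24.2]{Joh}; see \cite[Section 2.11]{CM}).
\end{itemize}

\section{No integral solution, no tight contact structure}\label{Sec-obstruction}

In this section, we describe a family of $2$--complexes, each with an even
cohomology class that tight contact structures cannot realize
(Lemma \ref{no_tight}).

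\begin{notation}\label{model}
A \emph{necklace} is an oriented closed surface formed by gluing, in a cycle,
seven connected surfaces of positive genus with two boundary circles each. We
orient the seven gluing circles so that they represent the same homology class.
This class is nonzero.
\begin{enumerate}
\item Take necklaces $F_1,\dots,F_k$, where $k\ge1$, and denote the gluing
circles of $F_j$ by $c_{j,1},\dots,c_{j,7}$. Take oriented connected compact
surfaces $P$ and $Q$ of positive genus, with $3k$ and $4k$ boundary circles. A
\emph{$(3,4)$--complex} $K$ is obtained by attaching $P$ and $Q$ to
$F_1\sqcup\dots\sqcup F_k$, by homeomorphisms of circles, so that
\[ \partial P=\sum_j(c_{j,1}+c_{j,2}+c_{j,3}),\qquad
   \partial Q=-\sum_j(c_{j,4}+c_{j,5}+c_{j,6}+c_{j,7}). \]
\item The \emph{binding} $L$ is the union of the circles $c_{j,i}$. The
\emph{pages} are $P$, $Q$, and the $7k$ pieces of the necklaces. Three pages
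meet along each binding circle.
\item An embedding of $K$ in a $3$--manifold is \emph{standard} if it is smooth
on every page, and if near each binding circle $K$ looks like
$S^1\times(\text{three radii})$ in $S^1\times D^2$. The three pages then induce
the same framing on that circle.
\end{enumerate}
\end{notation}

The complex $K$ is a graph of aspherical spaces, with vertex spaces $F_j$, $P$,
$Q$, glued along $\pi_1$--injective circles. So $K$ is aspherical, and its pages
are $\pi_1$--injective.

The group $H_2(K,L;\Z)$ is freely generated by the pages. Its subgroup
$H_2(K;\Z)$ consists of the \emph{cycles}, that is, the combinations
$y=\sum_R n_RR$ of pages with zero boundary. Define $w_K\in H^2(K;\R)$ by
\begin{equation}\label{def_w}
\langle w_K,y\rangle=\sum_R n_R\,\chi(R)+\frac{n_P}{2}.
\end{equation}

\begin{lemma}\label{no_tight}
Let $K$ be a $(3,4)$--complex, standardly embedded in an oriented closed
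$3$--manifold $M$. If $\xi$ is a tight contact structure on $M$, then
$e(\xi)|_K\neq w_K$ in $H^2(K;\R)$.
\end{lemma}

The proof has a homological part and a contact part.

\begin{lemma}\label{cycles}
There is a cycle $z\in H_2(K;\Z)$ with $n_P=4$ and $n_Q=3$. The class $w_K$
takes even values on $H_2(K;\Z)$.
\end{lemma}

\begin{proof}
The part of $\partial(4P+3Q)$ lying in $F_j$ is homologous in $F_j$ to
$(4\cdot3-3\cdot4)\,c_{j,1}=0$. So it bounds an integral combination of the
pages of $F_j$. Subtracting these combinations from $4P+3Q$ gives $z$.

Let $\sum n_RR$ be any cycle. Then $(3n_P-4n_Q)[c_{1,1}]=0$ in $H_1(F_1;\Z)$.
Hence $4$ divides $n_P$, and $n_P/2$ is even. Also, $\chi(R)$ has the parity of
the number of boundary circles of $R$, and the coefficients of the three pages
at any binding circle have even sum. So $\sum n_R\chi(R)$ is even.
\end{proof}

\begin{lemma}\label{position}
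Every framed link in a tight contact $3$--manifold is isotopic to a Legendrian
link $L$ with the following property. Let $R$ be an embedded oriented connected
compact surface of positive genus, with $R\cap L=\partial R\ne\emptyset$, which
induces the given framing on $\partial R$. Then
\[ \rot(R)\ge\chi(R). \]
\end{lemma}

\begin{proof}
Consider the Legendrian links in the given framed isotopy class all of whose
components have $\tw\le0$. Choose one, $L$, which maximizes the sum of the
twisting numbers. Given $R$, make it convex by (C1). This does not change
$\rot(R)$.

We claim that no component of $R_\pm$ is a disk $D$ bounded by a single dividing
arc $\delta$ and a segment of a boundary circle $c$. Suppose otherwise. The
frontier in $R$ of a thin regular neighborhood of $c\cup D$ is a curve $c'$
parallel to $c$, with
\[ \#(c'\cap\Gamma)=\#(c\cap\Gamma)-2. \]
If $c'$ meets $\Gamma$, it is nonisolating. If $c'$ misses $\Gamma$, it is
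nonisolating provided that both of its sides in $R$ meet $\Gamma$, and this
fails only when $\Gamma=\delta$. In that case, since $R$ has positive genus,
there is a nonseparating curve on the side of $c'$ away from $c$. That curve is
nonisolating, and folding along it by (C4) makes $c'$ nonisolating. So in every
case (C3) makes $c'$ Legendrian, and
\[ \tw(c')=-\tfrac12\,\#(c'\cap\Gamma)=\tw(c)+1\le0. \]
By (C1), the other components of $L$ keep their twisting numbers. Replacing $c$
by $c'$ preserves the framed isotopy class of $L$, so we contradict maximality.
This proves the claim.

By the claim and (C2), every disk component of $R_-$ has at least two dividing
arcs on its boundary. The other components have $\chi\le0$. Let $a$ be the
number of arc components of $\Gamma$. Each of them lies on exactly one component
of $R_-$, so $\chi(R_-)\le a/2$. Since $\chi(R)=\chi(R_+)+\chi(R_-)-a$, we
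obtain
\[ \rot(R)-\chi(R)=a-2\chi(R_-)\ge0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{no_tight}]
Frame the binding $L$ by the pages. Move $K$ by an ambient isotopy so that $L$
is as in Lemma \ref{position}. Then
\[ d(R)=\rot(R)-\chi(R) \]
is a nonnegative integer for every page $R$. The Euler class of $\xi|_K$
relative to the tangent field of $L$ lies in $H^2(K,L;\Z)$. It takes the value
$\rot(R)$ on $R$, and it maps to $e(\xi)|_K$. If $e(\xi)|_K=w_K$, then
\eqref{def_w} gives
\[ \sum_R n_R\,d(R)=\frac{n_P}{2} \]
for every cycle $\sum n_RR$. The cycles $F_j$ show that $d$ vanishes on all the
pages of the necklaces. The cycle $z$ of Lemma \ref{cycles} then yields
$4\,d(P)+3\,d(Q)=2$, which is impossible.
\end{proof}

\section{Some $(3,4)$--complex is a virtual retract}\label{Sec-virtual}

In this section, we construct the finite cover. No contact topology is involved.

\begin{lemma}\label{virtual}
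Let $M=\HH^3/\Pi$ be an oriented closed hyperbolic $3$--manifold. There are a
connected finite cover $\tilde M$ of $M$, a standardly embedded
$(3,4)$--complex $K\subset\tilde M$, and a map $r\colon\tilde M\to K$ whose
restriction to $K$ is homotopic to the identity.
\end{lemma}

We first find the fundamental group of $K$, and then $K$ itself.

\begin{lemma}\label{subgroup}
The group $\Pi$ has a subgroup isomorphic to the fundamental group of some
$(3,4)$--complex.
\end{lemma}

\begin{proof}
\emph{Step 1: a closed surface with a page attached.}
By (G1), take a quasiconvex surface subgroup $A$, and then another one, $B$,
whose limit circle separates two points of $\Lambda_A$. The circles $\Lambda_A$
and $\Lambda_B$ intersect and are distinct, so neither contains the other. By
(G2), the group $C=A\cap B$ is finitely generated, nontrivial, and of infinite
index in $B$.

By (G2) and (G3), there are finite-index subgroups $A'\le A$ and $B'\le B$
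containing $C$, such that $A'*_CB'$ embeds in $\Pi$. Write $A'=\pi_1(S)$ and
$B'=\pi_1(T)$ for oriented closed surfaces $S$ and $T$. After shrinking $B'$, we
have $C=\pi_1(W)$ for a $\pi_1$--injective compact subsurface $W\subset T$. The
boundary of $W$ is nonempty and consists of essential circles.

If all the components of $\overline{T\setminus W}$ are planar, then
$\chi(T)\ge\chi(W)-b$, where $b$ is the number of circles in $\partial W$. Since
$C$ is separable of infinite index, $W$ lifts to covers of $T$ of arbitrarily
large finite degree. So, after shrinking $B'$ again, we may assume that some
component $E$ of $\overline{T\setminus W}$ has positive genus. Denote its
oriented boundary circles by $\gamma_1,\dots,\gamma_k$.

Let $u\colon W\to S$ be a map inducing the inclusion $C\le A'$, and put
$X=S\cup_uT$. By van Kampen's theorem, $\pi_1(X)=A'*_CB'$. We view $X$ as a
graph of spaces. The vertex spaces are $S$ and the components of
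$\overline{T\setminus W}$. The edge spaces are the circles of $\partial W$,
which are $\pi_1$--injective on both sides.

\emph{Step 2: covers of the pieces.}
Fix $j$. By (G3), the essential loop $u(\gamma_j)$ lifts to a loop in some
finite cover of $S$ where it is homotopic to a simple closed curve. We may take
this curve to be nonseparating: if it separates, pass to a double cover that is
connected over each of its two sides. Let $F_j$ be the $7$--fold cyclic cover
dual to this curve. Then $F_j$ is a necklace, and its gluing circles
$c_{j,1},\dots,c_{j,7}$ are homotopic to seven lifts of $u(\gamma_j)$.

Let $P$ and $Q$ be the $3$--fold and the $4$--fold cyclic covers of $E$ dual to
a nonseparating simple closed curve in its interior. They are connected and of
positive genus. Each $\gamma_j$ has three lifts to $P$ and four lifts to $Q$,
all of degree one. Orient $P$ by the orientation of $E$, and $Q$ by the opposite
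one. For each $j$, attach these seven boundary circles to $F_j$ along the seven
lifts of $u(\gamma_j)$, in order. The resulting space $K'$ becomes a
$(3,4)$--complex after a homotopy of the attaching maps. The covering
projections fit together into a map of graphs of spaces $K'\to X$.

\emph{Step 3: injectivity.}
This map is injective on the vertex groups and bijective on the edge groups. The
attaching circles in any one vertex space of $K'$ are pairwise non-homotopic
there, so they are distinct lifts of attaching circles of $X$. These properties
imply that the induced equivariant map of Bass--Serre trees is injective on the
edges at each vertex. A locally injective map of trees is injective. Therefore,
an element in the kernel of $\pi_1(K')\to\pi_1(X)$ acts trivially on the tree of
$K'$. It thus lies in a vertex group, and is trivial. So $\pi_1(K')$ embeds in
$\pi_1(X)$, and hence in $\Pi$.
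\end{proof}

\begin{lemma}\label{spine}
Let $N$ be an orientable compact irreducible $3$--manifold which is homotopy
equivalent to a $(3,4)$--complex $K$. Then $N$ deformation retracts to a
standardly embedded copy of $K$.
\end{lemma}

\begin{proof}
Thicken $K$ to an orientable $3$--manifold $N_0$ as follows. Take a solid torus
for each binding circle, and a product $R\times I$ for each page $R$. Join each
annulus of $\partial R\times I$ to a longitudinal annulus on the corresponding
solid torus by a thickened annulus. This is a book of $I$--bundles whose pages
have negative Euler characteristic, with three pages at each binding. Such a
manifold is irreducible with incompressible boundary, and its characteristic
submanifold $V_0$ is the disjoint union of the solid tori and the products
$R\times I$; see \cite[Section 2.10]{CM}. In particular, the noncyclic group
$\pi_1(K)$ is freely indecomposable. So $\partial N$, which is nonempty because
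$H_3(K)=0$, is incompressible too.

Take a homotopy equivalence $h\colon N_0\to N$ as in (G5). It matches the
components of $V_0$ with those of $V$, and it maps the thickened annuli
homeomorphically onto $\overline{N\setminus V}$.

A component of $V$ matched with a solid torus has fundamental group $\Z$, so it
is a solid torus. Each of its three frontier annuli carries a generator, so they
are longitudinal. A component matched with $R\times I$ has a nonabelian free
fundamental group, so it is not Seifert fibered. Hence it is an $I$--bundle over
a compact surface $R'$, with vertical frontier. Then $h$ induces a homotopy
equivalence $R\to R'$ which embeds $\partial R$ in $\partial R'$. By Nielsen's
theorem \cite[Theorem 13.1]{Hem}, such a map is homotopic relative to
$\partial R$ to a homeomorphism.

Now take the middle sections of the $I$--bundles of $V$. Extend them across the
thickened annuli, and then by radial annuli to the cores of the solid tori. The
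result is a standardly embedded copy of $K$, and $N$ is a regular neighborhood
of it.
\end{proof}

\begin{proof}[Proof of Lemma \ref{virtual}]
Let $H\cong\pi_1(K)$ be a subgroup of $\Pi$ given by Lemma \ref{subgroup}. The
cycles $F_1$ and $z$ are independent, so $H_2(H;\Q)$ has dimension at least $2$.
By transfer, the same holds for all finite-index subgroups of $H$. Thus $H$ is
not virtually a closed surface group, and (G4) applies.

A closed neighborhood of the convex core of $\HH^3/H$ is an orientable compact
irreducible $3$--manifold homotopy equivalent to $K$. By Lemma \ref{spine}, we
may regard $K$ as standardly embedded in $\HH^3/H$, with $\pi_1(K)=H$.
Intersecting the two finite-index subgroups provided by (G4), we obtain a
finite-index subgroup $\tilde\Pi$ which retracts onto $H$, such that $K$ embeds
in $\tilde M=\HH^3/\tilde\Pi$. Since $K$ is aspherical, the retraction
$\tilde\Pi\to H$ is induced by a map $r\colon\tilde M\to K$, and $r|_K$ is
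homotopic to the identity.
\end{proof}

\section{Proof of the main theorem}\label{Sec-proof}

It remains to control the dual Thurston norm. This can be done inside $K$.

\begin{lemma}\label{norm}
Let $K$ be a $(3,4)$--complex, and let $g\colon\Sigma\to K$ be a map from an
oriented closed surface. Then
$|\langle w_K,g_*[\Sigma]\rangle|\le\chi_-(\Sigma)$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is connected and, since $\pi_2(K)=0$, not a sphere.
Write $g_*[\Sigma]=\sum n_RR$. Shrink each page $R$ to $R^\circ$ by removing an
open collar of its boundary. The circles of all the $\partial R^\circ$ are
bicollared and $\pi_1$--injective in $K$. Homotope $g$ to be transverse to them,
with the fewest possible preimage circles.

No preimage circle bounds a disk in $\Sigma$. Otherwise it would map with degree
zero to its target circle. Using $\pi_2(K)=0$, we could homotope the disk into
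that circle and push it off, which lowers the count. So the preimage circles cut
$\Sigma$ into pieces with $\chi\le0$.

The map $g^{-1}(R^\circ)\to R^\circ$ preserves boundaries and has degree $n_R$.
Applying \eqref{kneser} to its double, we get
$|n_R|\,|\chi(R)|\le-\chi(g^{-1}(R^\circ))$. Since
$|\chi(P)+\frac12|\le|\chi(P)|$, the definition \eqref{def_w} gives
\[ |\langle w_K,g_*[\Sigma]\rangle|\le\sum_R|n_R|\,|\chi(R)|
   \le-\sum_R\chi\big(g^{-1}(R^\circ)\big)\le-\chi(\Sigma). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $K\subset\tilde M$ and $r\colon\tilde M\to K$ from Lemma \ref{virtual}, and
set
\[ \tilde w=r^*w_K\in H^2(\tilde M;\R). \]
Then $\tilde w|_K=w_K$. By Lemma \ref{cycles}, $\tilde w$ is an even lattice
point. Lemma \ref{norm}, applied to the restrictions of $r$ to embedded
surfaces, shows that $\tilde w$ has dual Thurston norm at most $1$. The norm is
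exactly $1$, because the embedded surface $F_1$ satisfies
$\langle\tilde w,[F_1]\rangle=\chi(F_1)<0$. By Lemma \ref{no_tight}, no tight
contact structure on $\tilde M$ has real Euler class $\tilde w$.
\end{proof}

\section{Further discussion}\label{Sec-discussion}

Lemma \ref{no_tight} holds for either orientation of the ambient manifold, and
reversing the transverse orientation of a contact structure negates its Euler
class. So neither $\tilde w$ nor $-\tilde w$ is realized by a tight contact
structure, positive or negative. Our classes are constructed differently from
those of \cite{Liu}, and we do not decide whether those particular classes can
be realized by tight contact structures.

The argument also leaves open the virtual Euler class one conjecture
\cite[Question 9.4]{Yaz20}, which allows a given class to be pulled back to a
further finite cover. The class $w_K$ is excluded only because the excess $1/2$
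on $P$ cannot be traded for nonnegative integers. In a cover of $K$ where every
component over $P$ has even degree, the excesses pull back to integers, and this
obstruction disappears.

\end{document}
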